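# The Reducibility of Degenerate Principal Series of Complex Semisimple Groups

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $P$ be an arbitrary parabolic subgroup of a complex semisimple group $G$. For every character of $P$ we decide whether the induced representation of $G$ is irreducible. Constituents of smaller Gelfand–Kirillov dimension occur exactly when a root passes an explicit threshold. Constituents of full dimension are counted by the Springer correspondence.

**Key words:** Degenerate principal series, Harish-Chandra bimodules, Springer correspondence.

## 1. Introduction

A degenerate principal series is a representation induced from a character of a parabolic subgroup. Its reducibility is of interest for two reasons:

- These representations are the local components of degenerate Eisenstein series, and their quotients supply the local components of the residues.
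- Many small unitary representations occur among their constituents.

For complex groups, the classical criterion of Zhelobenko and Wallach [Zh, Wa] settles the case of a Borel subgroup. We extend it to all parabolic subgroups and all characters.

### 1.1 General setting

Let $G$ be a simply connected complex semisimple group, viewed as a real group. Connected reductive groups reduce to this case. Fix $T\subset B\subset P=LN$, and let $\Phi$ and $W$ be the root system and the Weyl group. The symbols $\Phi_L,\Delta_L,W_L,\rho_L$ refer to $L$, and $\rho_P=\rho-\rho_L$.

We write a character of $L$ as $\chi(t)=t^{-\lambda}\bar t^{-\mu}$. Here $\lambda,\mu\in\mathfrak t^*$ are orthogonal to $\Delta_L$, and $\lambda-\mu$ is an algebraic character of $P$. Let $I_P(\lambda,\mu)$ be the Harish-Chandra module obtained from $\chi$ by normalized induction. It has Gelfand–Kirillov dimension $2\dim N$. A subquotient is **large** if it has this dimension, and **small** otherwise. Put
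$$\lambda'=\lambda+\rho_L,\qquad \mu'=\mu+\rho_L,\qquad \Phi_\chi=\{\alpha\in\Phi:\langle\lambda',\alpha^\vee\rangle\in\mathbb Z\}.$$
We call $\chi$ **integral** if $\Phi_\chi=\Phi$. In general, let $G_\chi$ be the simply connected group with root system $\Phi_\chi$, and let $P_\chi$ be its parabolic subgroup attached to $\Delta_L$. By restriction, $(\lambda,\mu)$ defines an integral character of $P_\chi$.

The criterion has two ingredients.

**Thresholds.** Let $\Phi(L)$ be the set of roots $\alpha\notin\Phi_L$ for which $\Delta_L\cup\{\alpha\}$ is a base of the system of all roots in its linear span. Take the connected component of $\alpha$ in the Dynkin diagram of this base, with $\alpha$ marked. The tables in the Appendix attach to it a number $s_\alpha>0$.

**A finite induced representation.** Let $u$ be a Richardson element of $\mathfrak n$, let $Z$ be its centralizer in $G$, and set $Z_P=Z\cap P$. The top homology $H_u$ of the Springer fiber $\mathcal B_u$ carries commuting actions of $Z$ and $W$. We normalize the latter so that $H_0$ is the sign representation. The variety $C=P/B$ is a component of $\mathcal B_u$. For $\xi\in\mathfrak t^*$, let $p_\xi$ be the sum of the elements of its stabilizer $W_\xi$. Define
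$$Z_\chi=\operatorname{Stab}_Z\big(p_{\lambda'}[C]\big)\cap\operatorname{Stab}_Z\big(p_{\mu'}[C]\big),\qquad R_\chi=\operatorname{Ind}_{Z_P}^{Z_\chi}(\lambda-\mu).$$
The index $[Z:Z_P]$ is the degree of the moment map of $T^*(G/P)$, so $R_\chi$ is finite dimensional.

### 1.2 The goal

Our aim is the following theorem.

**Theorem 1.1.**

1. *The length of $I_P(\lambda,\mu)$ equals the length of the representation $I_{P_\chi}(\lambda,\mu)$ of $G_\chi$.*

*Assume now that $\chi$ is integral.*

2. *The large irreducible constituents of $I_P(\lambda,\mu)$ are in multiplicity-preserving bijection with the irreducible constituents of $R_\chi$.*
3. *There is a small constituent if and only if some $\alpha\in\Phi(L)$ satisfies*
$$\langle\lambda,\alpha^\vee\rangle\ge s_\alpha\quad\text{and}\quad\langle\mu,\alpha^\vee\rangle\ge s_\alpha.\tag{1.1}$$
*If no such root exists, then $I_P(\lambda,\mu)$ is semisimple.*

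*In particular, for integral $\chi$, the representation is irreducible if and only if no root satisfies (1.1) and $R_\chi$ is irreducible.*

For $P=B$ all thresholds equal $1$ and $Z=Z_P$, so we recover the classical criterion. The second ingredient disappears in many other cases too.

**Corollary 1.2.** *Suppose that $Z=Z_P$, and let $\chi$ be arbitrary. Then $I_P(\lambda,\mu)$ is reducible if and only if (1.1) holds for some root, where $\Phi(L)$ and $s_\alpha$ are computed in $\Phi_\chi$.*

This applies in type $A$, to the Jacobson–Morozov parabolic subgroup of any even nilpotent element, and to all maximal parabolic subgroups of $E_6$, $E_7$ and $E_8$. We do not describe the small constituents when they exist.

### 1.3 Main difficulties

- Degenerate principal series are not standard modules. Their intertwining operators can be invertible while the representation is reducible. We deal with this by restricting to a finite $W$-algebra, where the question becomes whether certain characters coincide.
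- The thresholds differ from the first $p$-adic reducibility points. The correction involves the special piece of a nilpotent orbit of the dual group.

### 1.4 Relation to earlier work

Conze-Berline and Duflo [CD] related these representations to generalized Verma modules and obtained sufficient conditions for irreducibility. Renard [Re] gives sufficient conditions for general real groups. More precise results are known in the following settings:

- Grassmannians of $GL_n$ [HL, Go], and spherical series on symmetric $R$-spaces (see [MS]).
- The unitary series of the symplectic group on projective space [Gr].
- Induction connected with unipotent representations and the unitary dual [BV, Ba, LMM].

The Kazhdan–Lusztig algorithm decides any single case, but we know of no earlier closed criterion for all $(G,P,\chi)$. For the $p$-adic problem in exceptional types, see [CJ, HS].

Our main tools are theorems of Losev [Lo1] and Dodd [Do]. The characters of the $W$-algebra used below come from Losev's parabolic induction [Lo2]. The use of his functor on induced bimodules also appears in [LMM].

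### 1.5 The outline of the paper

- Sections 2 and 3 collect the results that we quote.
- Section 4 determines the large constituents.
- Section 5 treats small constituents for maximal parabolic subgroups.
- Section 6 proves the main result and gives examples.
- The Appendix computes the thresholds.

## 2. Preliminaries

**Bimodules.** Put $U=U(\mathfrak g)$. A Harish-Chandra bimodule is a finitely generated $U$-bimodule with locally finite adjoint action. Harish-Chandra modules of $G$ are identified with such bimodules.

Let $\mathcal L(E,E')$ denote the ad-finite part of $\operatorname{Hom}_{\mathbb C}(E,E')$, and let $\vee$ be the duality of category $\mathcal O$. Set $M(\lambda)=U\otimes_{U(\mathfrak p)}\mathbb C_{\lambda-\rho_P}$, which has infinitesimal character $\lambda'$. We write $\operatorname{Dim}$ for Gelfand–Kirillov dimension. The following facts are standard (see [CD, Ja, BV]).

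- **(P1)** One has $I_P(\lambda,\mu)\simeq\mathcal L(M(\mu),M(\lambda)^\vee)$. Under the adjoint action this is the algebraic induction $\operatorname{Ind}_L^G(\lambda-\mu)$. Its contragredient is $I_P(-\lambda,-\mu)$, and complex conjugation of $G$ exchanges $\lambda$ and $\mu$. Both operations preserve $\operatorname{Dim}$.
- **(P2)** In the Grothendieck group,
$$[I_P(\lambda,\mu)]=\sum_{w\in W_L}\operatorname{sgn}(w)\,[I_B(w\lambda',\mu')].$$
This class is the same for all parabolic subgroups with Levi factor $L$.
- **(P3)** If $J$ is the left or right annihilator of a Harish-Chandra bimodule $Y$, then $\operatorname{Dim}Y=\operatorname{Dim}U/J$. If $E$ is a simple highest weight module, then $\operatorname{Dim}U/\operatorname{Ann}E=2\operatorname{Dim}E$. Induction from a parabolic subgroup $L'N'$ increases $\operatorname{Dim}$ by $2\dim N'$.

**Coherent families.** A coherent family assigns to every integral weight $\xi$ a virtual module $\theta(\xi)$ with infinitesimal character $\xi$, in such a way that
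$$V\otimes\theta(\xi)=\sum_\nu\theta(\xi+\nu)$$
for every finite dimensional $G$-module $V$. Here $\nu$ runs over the weights of $V$ with multiplicity. The group $W$ acts by $(w\theta)(\xi)=\theta(w^{-1}\xi)$. The next lemma is well known (compare [Vo1, Chapter 7]). We recall its proof to show that it uses only this definition.

**Lemma 2.1.** *A coherent family that vanishes at one regular weight is zero. Moreover, $\theta(\xi)=0$ if and only if $p_\xi\theta=0$.*

*Proof.* Suppose that $\theta(\xi)=0$. Choose a regular integral weight $\nu$ in a chamber whose closure contains $\xi$. Tensor with the simple module of extreme weight $\nu$, and take the part with infinitesimal character $\xi+\nu$. Comparison of lengths gives
$$\sum_{w\in W_\xi}\theta(w(\xi+\nu))=0.\tag{2.1}$$

If $\theta$ vanishes at a regular weight, translation shows that it vanishes on the closed chamber containing that weight. Applying (2.1) on each wall, we find that it vanishes on the adjacent chambers, and hence everywhere.

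For general $\xi$, (2.1) says that $p_\xi\theta$ vanishes at a regular weight, so $p_\xi\theta=0$. The converse follows by evaluation at $\xi$. ∎

## 3. Finite $W$-algebras

Let $\mathbb O$ be the orbit of $u$. Complete $u$ to an $\mathfrak{sl}_2$-triple, with centralizer $Q\subset Z$, Slodowy slice $S$ and finite $W$-algebra $\mathcal W$. Let $\mathfrak m'\subset U$ be the shifted nilpotent subalgebra that defines $\mathcal W$.

**Theorem 3.1** ([Lo1, Theorem 1.3.1 and Section 3]; see also [Gi]). *There is an exact tensor functor $Y\mapsto Y_\dagger$ from Harish-Chandra bimodules to $Q$-equivariant $\mathcal W$-bimodules, with $U_\dagger=\mathcal W$ and the following properties.*

1. *It is the Whittaker reduction of $Y/Y\mathfrak m'$.*
2. *A good filtration on $Y$ induces a filtration with $\operatorname{gr}Y_\dagger=\operatorname{gr}Y\otimes_{\mathbb C[\mathfrak g]}\mathbb C[S]$, compatibly with products and with $Q$.*
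3. *Consider the bimodules supported on $\overline{\mathbb O}$, modulo those supported on its boundary. The functor embeds this quotient category as a full subcategory that is closed under subquotients.*

For a $\mathcal W$-module $E$, one defines $V\otimes E$ as $(V\otimes U)_\dagger\otimes_{\mathcal W}E$. Thus coherent families of $\mathcal W$-modules make sense, and Lemma 2.1 applies to them.

Let $E$ be a finite dimensional $\mathcal W$-module with trivial infinitesimal character. Skryabin's equivalence turns $E$ into a $U$-module, which we localize on $G/B$. Take its characteristic cycle for the Kazhdan filtration, and intersect with the preimage of $S$. This gives a class $cc(E)\in H_u$.

**Theorem 3.2** ([Do]; see also [LO, Section 7]). *The map $\theta\mapsto cc(\theta(-\rho))$, from coherent families of finite dimensional $\mathcal W$-modules to $H_u$, is injective and $W$-equivariant.*

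In both actions, a simple reflection acts by $-1$ on whatever is pulled back from the corresponding minimal partial flag variety.

## 4. The large constituents

In Sections 4 and 5 all characters are integral. Set $X=G/P$, and let $\mathcal X$ be the fiber over $u$ of the moment map of $T^*X$. It is a finite set on which $Q$ acts transitively. Each $x\in\mathcal X$ gives a component $C_x$ of $\mathcal B_u$, namely the fiber of $\pi:G/B\to X$ over $x$. The base point $x_0$ gives $C$.

### 4.1 Differential operators

For homogeneous vector bundles $\mathcal F,\mathcal F'$ on $X$, let $\mathcal D(\mathcal F,\mathcal F')$ be the sheaf of differential operators from $\mathcal F$ to $\mathcal F'$. Let $D(\mathcal F,\mathcal F')$ be its space of global sections.

Let $\mathcal L_\lambda$ be the line bundle whose fiber at $x_0$ is the character $\lambda+\rho_P$. Put
$$D_{\lambda,\mu}=D(\mathcal L_\mu,\mathcal L_\lambda),\qquad D_\lambda=D_{\lambda,\lambda}.$$
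The local cohomology of $\mathcal L_\lambda$ at $x_0$ is $M(\lambda)$. The trivial bundle corresponds to $\lambda_0=-\rho_P$.

**Lemma 4.1.**

1. *The higher cohomology groups of $\mathcal D(\mathcal F,\mathcal F')$ are Harish-Chandra bimodules supported on the boundary of $\mathbb O$.*
2. *One has $(D_\lambda)_\dagger=\mathbb C[\mathcal X]$. Hence the map $\mathcal W\to(D_\lambda)_\dagger$ defines characters $\phi_{\lambda,x}$ of $\mathcal W$, one for each $x\in\mathcal X$.*
3. *The bimodule $(D_{\lambda,\mu})_\dagger$ is a sum of lines indexed by $\mathcal X$ and permuted by $Q$. On the line at $x$, the algebra $\mathcal W$ acts by $\phi_{\lambda,x}$ from the left and by $\phi_{\mu,x}$ from the right. The group $Q\cap P$ acts on the line at $x_0$ by $\lambda-\mu$.*

*Proof.* The associated graded sheaf for the order filtration is the pullback of $\mathcal Hom(\mathcal F,\mathcal F')$ to $T^*X$. The moment map is proper, with image $\overline{\mathbb O}$, and it is finite and étale over $\mathbb O$. So the cohomology of this pullback is finitely generated over $\mathbb C[\mathfrak g]$, and in positive degrees it is supported on the boundary.

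The spectral sequence of the filtration gives (1). It also shows that $\operatorname{gr}D(\mathcal F,\mathcal F')$ agrees over $\mathbb O$ with the sections of the pullback. The slice meets $\overline{\mathbb O}$ only at $u$, and transversally. By Theorem 3.1(2),
$$\operatorname{gr}D(\mathcal F,\mathcal F')_\dagger=\bigoplus_{x\in\mathcal X}\operatorname{Hom}(\mathcal F_x,\mathcal F'_x).\tag{4.1}$$

In particular, $\operatorname{gr}(D_\lambda)_\dagger=\mathbb C[\mathcal X]$. A finite dimensional reduced graded algebra is concentrated in degree zero, which proves (2).

Let $e_x\in\mathbb C[\mathcal X]$ be the primitive idempotents. By (4.1), the space $e_x(D_{\lambda,\mu})_\dagger e_y$ vanishes for $x\ne y$. For $x=y$ it is the line described in (3). ∎

If $\xi$ is integral and positive on $\Delta_L$, let $\mathcal F_\xi$ be the bundle whose fiber is the simple $L$-module of highest weight $\xi-\rho_L+\rho_P$. Extend this to all integral weights, as a virtual bundle, by requiring antisymmetry under $W_L$. Then $\mathcal F_{\lambda'}=\mathcal L_\lambda$, and the Weyl character formula gives
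$$[V\otimes\mathcal F_\xi]=\sum_\nu[\mathcal F_{\xi+\nu}].\tag{4.2}$$

**Lemma 4.2.** *The bimodules $I_P(\lambda,\mu)$ and $D_{\lambda,\mu}$ have the same large constituents, with multiplicity.*

*Proof.* Consider the two expressions
$$\sum_i(-1)^i[H^i(X,\mathcal D(\mathcal F_\eta,\mathcal F_\xi))]\qquad\text{and}\qquad\sum_{w\in W_L}\operatorname{sgn}(w)[I_B(w\xi,\eta)].$$
Both are coherent families in $(\xi,\eta)$. For the first, this follows from (4.2). We compare them at the regular point $(\lambda_0',\lambda_0')$.

- The structure sheaf of $T^*X$ has no higher cohomology. Hence the first expression is $[D_{\lambda_0}]$, and $D_{\lambda_0}\simeq\mathbb C[G/L]$ as a $G$-module (see [BB]).
- By (P2), the second expression is $[I_P(\lambda_0,\lambda_0)]$. The module $M(\lambda_0)$ is simple, by Lemma 5.1(1) below, whose proof is independent of this section. Thus (P1) identifies this bimodule with $\mathcal L(M(\lambda_0),M(\lambda_0))$.
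- The algebra $D_{\lambda_0}$ acts faithfully on the module $M(\lambda_0)$ of delta functions, so it embeds in this bimodule. The two have the same $G$-types, with finite multiplicities. Hence they are equal.

By Lemma 2.1 the two families coincide. Now evaluate at $(\lambda',\mu')$ and use Lemma 4.1(1). ∎

### 4.2 Coincidences of characters

**Proposition 4.3.** *For $x,y\in\mathcal X$, one has $\phi_{\lambda,x}=\phi_{\lambda,y}$ if and only if $p_{\lambda'}[C_x]=p_{\lambda'}[C_y]$.*

*Proof.* The algebra $(D_{\lambda_0})_\dagger=\mathbb C[\mathcal X]$ acts from the right on $D(\mathcal O_X,\mathcal F)_\dagger$. By Lemma 4.1(1), this space is an exact functor of $\mathcal F$. It follows from (4.2) that
$$\theta_x(\xi)=[D(\mathcal O_X,\mathcal F_\xi)_\dagger\,e_x]$$
is a coherent family of finite dimensional left $\mathcal W$-modules. By Lemma 4.1(3), $\theta_x(\lambda')=[\phi_{\lambda,x}]$.

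We compute its cycle.

- The longest element of $W_L$ sends $\lambda_0'$ to $-\rho$. Hence $\theta_x(-\rho)=\pm[\phi_{\lambda_0,x}]$, with a sign independent of $x$.
- By Theorem 3.1(1), Skryabin's equivalence sends $(D_{\lambda_0})_\dagger$ to $D_{\lambda_0}/D_{\lambda_0}\mathfrak m'$.
- The left $U$-module $D_{\lambda_0}$ is the space of sections of $\pi^*\mathcal D_X$. So the quotient above localizes to $\pi^*(\mathcal D_X/\mathcal D_X\mathfrak m')$.
- Over the slice, the associated graded sheaf of this module is the structure sheaf of the disjoint union of the $C_x$. The symbol of right multiplication by $e_x$ is the characteristic function of $C_x$.

Thus $cc(\phi_{\lambda_0,x})=[C_x]$. By Lemma 2.1, the family $\theta_x-\theta_y$ vanishes at $\lambda'$ exactly when $p_{\lambda'}$ annihilates it. By Theorem 3.2, this means that $p_{\lambda'}([C_x]-[C_y])=0$. ∎

**Proposition 4.4.** *The large constituents of $I_P(\lambda,\mu)$ correspond, with multiplicities, to the constituents of $R_\chi$.*

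*Proof.* By Lemma 4.2 and Theorem 3.1(3), it suffices to decompose the equivariant bimodule $(D_{\lambda,\mu})_\dagger$.

By Lemma 4.1, it is a sum of joint eigenspaces for the two actions of $\mathcal W$, and $Q$ permutes these transitively. By Proposition 4.3, the eigenspace containing the line at $x_0$ has stabilizer $Q\cap Z_\chi$. This group acts on the eigenspace by the representation induced from the character $\lambda-\mu$ of $Q\cap P$.

The unipotent radical of $Z$ acts trivially on $R_\chi$, so this representation is $R_\chi$. Equivariant sub-bimodules correspond to its subrepresentations, and the claim follows. ∎

### 4.3 A criterion for semisimplicity

**Lemma 4.5.** *If $I=I_P(\lambda,\mu)$ has no nonzero small submodule and no nonzero small quotient, then it is semisimple and all its constituents are large.*

*Proof.* The module $M(\mu)$ is a $D_\mu$-module. The module $M(\lambda)^\vee$ is the space of sections of a line bundle over the big cell of $G/P^-$, where $P^-$ is the opposite parabolic subgroup. So it is a module over the algebra $D'$ of global differential operators on that bundle. By (P1), $I$ is a $(D',D_\mu)$-bimodule.

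The groups $P$ and $P^-$ have the same Richardson orbit. By Lemma 4.1(2), both $D'_\dagger$ and $(D_\mu)_\dagger$ are products of copies of $\mathbb C$. Hence both actions of $\mathcal W$ on $I_\dagger$ are diagonalizable. Since $Q$ is reductive, $I_\dagger$ is semisimple. By Theorem 3.1(3), $I$ is semisimple modulo small bimodules.

All constituents of the socle $I_0$ of $I$ are large. Suppose that $I_0\neq I$. Then $I/I_0$ is not small, so $I_0$ has a nonzero complement in the quotient category. Represent this complement by a submodule $I_1\subset I$. The intersection $I_1\cap I_0$ is small, hence zero. This is impossible, because $I_1$ contains a simple submodule. ∎

## 5. The small constituents

### 5.1 Simple generalized Verma modules

**Lemma 5.1.**

1. *If $(\lambda,\beta)\le0$ for every root $\beta$ of $\mathfrak n$, then $M(\lambda)$ is simple.*
2. *If $M(\lambda)$ or $M(\mu)$ is simple, then $I_P(\lambda,\mu)$ has no nonzero small submodule.*

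*Proof.* Part (1) is the usual Casimir argument. A proper nonzero submodule has a highest weight $\lambda-\rho_P-\nu$, where $-\nu\ne0$ is an $L$-dominant weight of $U(\mathfrak n^-)$. Then
$$|\lambda'-\nu|^2-|\lambda'|^2=|\nu|^2-2(\lambda,\nu)-2(\rho_L,\nu)>0,$$
which contradicts the equality of infinitesimal characters.

For (2), we may assume by (P1) that $M(\mu)$ is simple. Let $Y\ne0$ be a sub-bimodule of $\mathcal L(M(\mu),M(\lambda)^\vee)$, with right annihilator $J$. Every element of $Y$ vanishes on $JM(\mu)$, so $JM(\mu)=0$. By (P3), $\operatorname{Dim}Y\ge2\dim N$. ∎

### 5.2 Maximal parabolic subgroups

Assume that $P$ is maximal, with fundamental weight $\omega$. We write $M(s)$ and $I_P(a,b)$ for $M(s\omega)$ and $I_P(a\omega,b\omega)$. The integral parameters form a coset of $\mathbb Z$. Let $s_P$ be the least integral parameter at which $M(s)$ is reducible. It exists because $M(s)$ has a finite dimensional quotient for large $s$, and it is positive by Lemma 5.1(1).

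**Proposition 5.2.** *The module $M(s)$ is reducible exactly for $s\ge s_P$. If $a,b\ge s_P$ or $a,b\le-s_P$, then $I_P(a,b)$ has a small constituent. Otherwise it is semisimple, with no small constituent.*

*Proof.* Let $E(s)$ be the simple quotient of $M(s)$. The module $M(s)$ is free of rank one over the domain $U(\mathfrak n^-)$. So it is reducible exactly when $\operatorname{Dim}E(s)<\dim N$.

Suppose that $M(b)$ is reducible and $a\ge b$. Let $V$ be the simple module of highest weight $(a-b)\omega$. The highest weight of $V\otimes E(b)$ is that of $M(a)$. This has two consequences:

- $E(a)$ is a subquotient of $V\otimes E(b)$, so $M(a)$ is reducible.
- There is a nonzero homomorphism $V\otimes E(b)\to M(a)^\vee$. Thus $\mathcal L(E(b),M(a)^\vee)$ is a nonzero sub-bimodule of $I_P(a,b)$. It is killed on the right by $\operatorname{Ann}E(b)$, so it is small by (P3).

The symmetries in (P1) give the other cases with a small constituent. In all remaining cases, one of $M(a),M(b)$ is simple, and so is one of $M(-a),M(-b)$. By Lemma 5.1(2) and duality, there is no small submodule or quotient. Lemma 4.5 completes the proof. ∎

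### 5.3 A formula for the threshold

We pass to the dual Lie algebra $\check{\mathfrak g}$. Grade the nilradical as $\check{\mathfrak n}=\bigoplus_{j\ge1}\check{\mathfrak n}_j$ by means of $\omega$, and decompose it under a principal $\mathfrak{sl}_2$ of $\check{\mathfrak l}$. A **string** $(j,\ell)$ is an irreducible summand of $\check{\mathfrak n}_j$ of dimension $\ell+1$. Strings are counted with multiplicity.

Let $\check{\mathbb O}_L$ be the orbit of a regular nilpotent element of $\check{\mathfrak l}$. Let $2c$ be its codimension in the closure of the smallest special orbit above it.

**Proposition 5.3.** *The threshold $s_P$ is the least integral parameter $s\ge0$ for which more than $c$ strings satisfy $\ell<2js$.*

*Proof.* Let $s\ge0$ and $\xi=s\omega+\rho_L$. Let $J_\xi$ be the maximal ideal of $U$ with infinitesimal character $\xi$.

The spherical constituent of $I_P(s,s)$ is $U/J_\xi$. Every other constituent has its annihilators inside $J_\xi$, so its dimension is no smaller. By Proposition 5.2, $M(s)$ is therefore simple exactly when $U/J_\xi$ has associated variety $\overline{\mathbb O}$.

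Let $d$ denote Barbasch–Vogan duality, and let $\check{\mathbb O}_\xi$ be the Richardson orbit induced from the centralizer of $\xi$ in $\check{\mathfrak g}$. We use three facts from [BV, Sections 3–5 and Appendix]:

- The associated variety of $U/J_\xi$ is the closure of $d(\check{\mathbb O}_\xi)$.
- One has $\mathbb O=d(\check{\mathbb O}_L)$.
- The map $d$ reverses the closure order, is a bijection on special orbits, and $d^2$ sends an orbit to the smallest special orbit above it.

Since $d(\check{\mathbb O}_\xi)\le\mathbb O$ and Richardson orbits are special, we get $\check{\mathbb O}_\xi\ge d^2(\check{\mathbb O}_L)$. Equality holds exactly when $M(s)$ is simple.

It remains to compare dimensions. Let $r$ be the rank and $m$ the number of strings. Then $\check{\mathbb O}_L$ has codimension $r+2m$ in $\check{\mathfrak g}$. On a string, $\xi$ takes the integer values
$$js-\ell/2,\ \dots,\ js+\ell/2,$$
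and zero is among them exactly when $\ell\ge2js$. If $k$ strings satisfy $\ell<2js$, then $\check{\mathbb O}_\xi$ has codimension $r+2(m-k)$. Thus $k\ge c$, with equality exactly when $M(s)$ is simple. ∎

The values of $s_P$ are listed in the Appendix. They are the thresholds of Section 1.1.

## 6. Proof of the main result

*Proof of Theorem 1.1.* **Part (1).** Let $W_\chi$ be the Weyl group of $\Phi_\chi$. It contains $W_L$.

By the Bernstein–Gelfand equivalence [BG], the decomposition numbers of the series $I_B(w\lambda',\mu')$, for $w\in W_\chi$, are decomposition numbers of Verma modules. By [So, Theorem 11], these depend only on the Coxeter group $W_\chi$ and on the positions of $\lambda'$ and $\mu'$ relative to its walls. These data are the same for $G$ and $G_\chi$, and so is formula (P2). We obtain a multiplicity-preserving bijection between the constituents of the two representations.

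**Part (2)** is Proposition 4.4.

**Part (3).** For $\alpha\in\Phi(L)$, let $L_\alpha$ be the Levi subgroup with base $\Delta_L\cup\{\alpha\}$. It has two parabolic subgroups with Levi factor $L$. They correspond to $\alpha$ and to a second root $\alpha'\in\Phi(L)$, for which $s_{\alpha'}=s_\alpha$. The pairings of $\lambda$ and $\mu$ with $\alpha'^\vee$ are the negatives of those with $\alpha^\vee$.

Suppose that $\alpha$ satisfies (1.1). By Proposition 5.2, the representation of $L_\alpha$ induced from $\chi$ has a small constituent. By (P2), (P3) and induction in stages, so does $I_P(\lambda,\mu)$.

Now suppose that no root satisfies (1.1).

- By Proposition 5.2, the two representations of each $L_\alpha$ induced from $\chi$ are semisimple. By (P2) they have the same class, so they are isomorphic.
- Any two parabolic subgroups with Levi factor $L$ are joined by a chain of adjacent ones. By induction in stages, all the representations $I_{P'}(\lambda,\mu)$ are isomorphic.
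- Choose $P'$ so that $(\lambda,\beta)\le0$ for all roots $\beta$ of its nilradical. Lemma 5.1 shows that there is no small submodule.
- Apply the same lemma to $I_{P'^-}(-\lambda,-\mu)$ and dualize. This shows that there is no small quotient.

By Lemma 4.5, $I_P(\lambda,\mu)$ is semisimple and has no small constituent. ∎

*Proof of Corollary 1.2.* If (1.1) holds in $\Phi_\chi$, then $I_{P_\chi}(\lambda,\mu)$ has both a small and a large constituent. Part (1) gives reducibility.

Otherwise, all constituents of $I_{P_\chi}(\lambda,\mu)$ have the same associated variety, so they belong to one two-sided cell of $W_\chi$. The bijection in part (1) preserves cells, and $\operatorname{Dim}$ is constant on cells (see [BV, Section 3]). Hence every constituent of $I_P(\lambda,\mu)$ is large.

The multiplicity along $\mathbb O$ depends only on the restriction to the maximal compact subgroup [Vo2], and thus only on $\lambda-\mu$. By Lemmas 4.1 and 4.2, it equals $[Z:Z_P]=1$. So there is just one constituent. ∎

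The maximal parabolic subgroups of $E_6,E_7,E_8$ satisfy $Z=Z_P$ for the following reason. Either $P$ is the Jacobson–Morozov parabolic subgroup of an even element, or $\mathbb O$ is one of
$$2A_1,\ A_2+2A_1\ \text{ in }E_6,\qquad A_4+A_2+A_1,\ A_6+A_1\ \text{ in }E_8.$$
These four orbits have connected centralizers in the adjoint group [CM].

**Remark 6.1.** Suppose that $Z$ acts on $H_u$ through an abelian group, as it does in the classical types. Write $H_u=\bigoplus_\psi\psi\otimes\sigma_\psi$, and put
$$t_\psi(\xi)=\sum_{w\in W_\xi}\sum_{v\in W_L}\operatorname{sgn}(v)\operatorname{tr}\sigma_\psi(wv).$$
The classes $[C_x]$ form a basis of the $W_L$-sign part of $H_u$ [BM]. A product of two orthogonal projections vanishes exactly when its trace does. Therefore $Z_\chi$ is the intersection of the kernels of those $\psi$ for which $t_\psi(\lambda')\ne0$ or $t_\psi(\mu')\ne0$. In this case the criterion involves only characters of $W$.

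**Example 6.2.** Let $G=E_7$, with $L$ of type $D_6$, and let $a-b\in\mathbb Z$. The system $\Phi_\chi$ is $E_7$ for $a\in\frac12+\mathbb Z$, it is $D_6\times A_1$ for $a\in\mathbb Z$, and it is $D_6$ otherwise. Hence $I_P(a,b)$ is reducible exactly when $(a,b)$ or $(-a,-b)$ lies in
$$\{1,2,3,\dots\}^2\ \cup\ \{\tfrac72,\tfrac92,\dots\}^2.$$
In particular, $I_P(\frac12,\frac12)$ is irreducible, although its $p$-adic analogue is reducible [HS].

**Example 6.3.** Let $G=G_2$, with $\Delta_L$ the long simple root, and let $a,b\in\frac12+\mathbb Z$. Here $Z$ acts through $S_3$, and $\mathcal X$ has three points. On the differences $[C_x]-[C_y]$, long root reflections act by $-1$ and short root reflections act by $1$. So the three classes become equal under $p_\xi$ exactly when $\xi$ is orthogonal to a long root. For $\xi=a\omega+\rho_L$, this means $a=\pm\frac12$.

Consequently $I_P(a,b)$ is reducible exactly when $a,b\ge\frac52$, or $a,b\le-\frac52$, or $a,b\in\{\pm\frac12\}$. In the last case it is a sum of two irreducible representations, since a character of $S_2$ induces to a sum of two irreducible representations of $S_3$.

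## Appendix. The thresholds

We apply Proposition 5.3. Nodes are numbered as in Bourbaki, and $V_\ell$ has dimension $\ell+1$. Special orbits and orbit dimensions are taken from [CM]. The strings are also computed in [He].

**Classical types.** Mark the node $k$. In type $A_{n-1}$ one has $\check{\mathfrak n}=V_{k-1}\otimes V_{n-k-1}$. At a spin node, $\check{\mathfrak n}=\check{\mathfrak n}_1$ is $S^2V_{n-1}$ for $B_n$ and $\Lambda^2V_{n-1}$ for $D_n$. In these cases $c=0$. At the remaining nodes the data are as follows.

| Type | $\check{\mathfrak n}_1$ | $\check{\mathfrak n}_2$ | Parts of $\check{\mathbb O}_L$ |
|---|---|---|---|
| $B_n$ | $V_{k-1}\otimes V_{2n-2k-1}$ | $S^2V_{k-1}$ | $k,k,2n-2k$ |
| $C_n$ | $V_{k-1}\otimes V_{2n-2k}$ | $\Lambda^2V_{k-1}$ | $k,k,2n-2k+1$ |
| $D_n$ | $V_{k-1}\otimes(V_{2n-2k-2}\oplus V_0)$ | $\Lambda^2V_{k-1}$ | $k,k,2n-2k-1,1$ |

When the partition is not special, replacing $k,k$ by $k+1,k-1$ gives the special orbit above it, and $c=1$. The Clebsch–Gordan rule gives the following values.

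| Type | Node | $c$ | $s_P$ |
|---|---|---|---|
| $A_{n-1}$ | $k$ | 0 | $1+\lvert n-2k\rvert/2$ |
| $B_n$ | $k=1$ | 1 | $n-1/2$ |
| $B_n$ | $k<n$ even | 0 | 1 |
| $B_n$ | $1<k<n$ odd, $3k<2n$ | 1 | 3/2 |
| $B_n$ | $k<n$ odd, $3k>2n$ | 0 | 1/2 |
| $B_n$ | $k=n$ | 0 | 1 for $n$ odd, 2 for $n$ even |
| $C_n$ | $k=1$ | 0 | $n$ |
| $C_n$ | $k>1$ odd | 0 | 1 |
| $C_n$ | $k$ even, $3k\le2n$ | 0 | 1/2 |
| $C_n$ | $k$ even, $3k>2n$ | 1 | 3/2 |
| $D_n$ | $k\le n-2$ odd | 0 | 1 |
| $D_n$ | $k\le n-2$ even, $3k<2n$ | 1 | 3/2 |
| $D_n$ | $k\le n-2$ even, $3k\ge2n$ | 0 | 1/2 |
| $D_n$ | $k=n-1,n$ | 0 | 1 for $n$ even, 2 for $n$ odd |

**Exceptional types.** Order the strings by $\ell/j$. In every case the first $c$ strings are $(j,j-2)$ for $2\le j\le c+1$. The table gives the next string, and $s_P$ is the least integral parameter exceeding its value of $\ell/2j$. When $c>0$, the table also gives the special orbit above $\check{\mathbb O}_L$.

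| Type | Node | Special orbit | $c$ | Next string | $s_P$ |
|---|---|---|---|---|---|
| $G_2$ | 1 | $G_2(a_1)$ | 1 | (1,3) | 5/2 |
| $G_2$ | 2 | $G_2(a_1)$ | 2 | (1,1) | 3/2 |
| $F_4$ | 1 | | 0 | (1,0) | 1 |
| $F_4$ | 2 | $F_4(a_3)$ | 3 | (1,1) | 3/2 |
| $F_4$ | 3 | $F_4(a_3)$ | 2 | (1,1) | 3/2 |
| $F_4$ | 4 | | 0 | (2,0) | 1/2 |
| $E_6$ | 1, 6 | | 0 | (1,4) | 3 |
| $E_6$ | 2 | $E_6(a_3)$ | 1 | (1,3) | 5/2 |
| $E_6$ | 3, 5 | | 0 | (1,1) | 3/2 |
| $E_6$ | 4 | $D_4(a_1)$ | 2 | (1,1) | 3/2 |
| $E_7$ | 1 | $E_7(a_3)$ | 1 | (1,5) | 7/2 |
| $E_7$ | 2, 4, 5, 7 | | 0 | (1,0) | 1 |
| $E_7$ | 3 | $E_7(a_5)$ | 2 | (1,1) | 3/2 |
| $E_7$ | 6 | | 0 | (2,0) | 1/2 |
| $E_8$ | 1 | $E_8(a_5)$ | 1 | (1,3) | 5/2 |
| $E_8$ | 2 | $E_8(b_6)$ | 1 | (2,4) | 3/2 |
| $E_8$ | 3, 4 | | 0 | (2,0) | 1/2 |
| $E_8$ | 5 | $E_8(a_7)$ | 4 | (1,1) | 3/2 |
| $E_8$ | 6 | | 0 | (4,2) | 1 |
| $E_8$ | 7 | $E_8(b_5)$ | 2 | (1,1) | 3/2 |
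| $E_8$ | 8 | $E_8(a_3)$ | 1 | (1,9) | 11/2 |
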